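# Higher theta lifts of all irreducible representations of $p$-adic general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For type II dual pairs over a non-archimedean local field, we identify the derived theta functor with an explicit functor on sheaves on moduli of quiver representations. This gives a geometric formula for the composition factors of every higher theta lift of every irreducible representation. When the relevant poles of the Godement–Jacquet $L$-functions are simple, we evaluate the formula by Kazhdan–Lusztig polynomials. We also determine which unitary representations have irreducible big theta lift, proving a conjecture of Wu, and compute the projective dimension of the Weil representation.

## 1. Introduction

Let $D$ be a central division algebra over a non-archimedean local field $F$. Put $G_n=\mathrm{GL}_n(D)$ and $\nu=|\mathrm{Nrd}|^{\deg D}$. Write $\mathbf 1_n$ for the trivial representation and $\times$ for normalized induction. The Weil representation of $G_n\times G_m$ on $\mathcal S(M_{n,m}(D))$ is
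$$\omega_{n,m}(g,h)\varphi(X)=\nu(g)^{-m/2}\nu(h)^{n/2}\varphi(g^{-1}Xh).$$
The higher theta lifts of an irreducible representation $\pi$ of $G_n$ are
$$\Theta^r_{n,m}(\pi)=H_r(G_n,\omega_{n,m}\otimes\pi^\vee)\cong \operatorname{Ext}^r_{G_n}(\omega_{n,m},\pi)_{\rm sm}^\vee .$$
The big theta lift is $\Theta^0$. Throughout,
$$t=m-n,\qquad s=(t+1)/2,\qquad \Gamma=s+\mathbb Z .$$
We normalize $L(x,\pi)$ as in [Dr]. Its pole order at $x$ is the number of Langlands segments of $\pi$ with upper endpoint $\nu^{-x}$.

### Previous results

Mínguez [Mi] determined the unique irreducible quotient of $\Theta^0(\pi)$. Adams, Prasad and Savin [APS] computed the alternating sum of the $\Theta^r(\pi)$.

For $D=F$ and $m\ge n$, Chen, Li, Long, Tang and Zou [C+], extending [FSX], computed all $\Theta^r(\pi)$ when $L(x,\pi)$ or $L(x,\pi^\vee)$ is holomorphic at $s$. They also treated characters, and showed that $\omega_{n,m}$ is $G_n$-projective exactly when $m\ge 2n-1$.

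When both $L$-functions have a pole, only special families were understood. Wu [Wu] computed $\Theta^0$ for Arthur-type representations with a simple pole, and conjectured an irreducibility criterion for poles of any order. Droschl [Dr] computed the higher lifts of ladders for $m\ge n$, and of balanced multisegments for $m=n$.

### New results

By §2 it suffices to treat representations *supported on $\Gamma$*, meaning with cuspidal support in $\{\nu^x:x\in\Gamma\}$. Assume $t\ge0$. Let $\Sigma=[1-s,s-1]$, a segment of length $t$.

Let $Q$ be the quiver with vertex set $\Gamma$ and one arrow between $x$ and $x+1$. This arrow is $x+1\to x$ if both vertices lie in $\Sigma$, and $x\to x+1$ otherwise. For a $\Gamma$-graded complex vector space $V$, let $\mathcal M_V=[E_V/G_V]$ be the stack of representations of $Q$ on $V$. We denote all structure maps by $N$. The orbits $\mathcal O_{\mathfrak m}\subset E_V$ correspond to multisegments $\mathfrak m=\sum\Delta_i$, with representatives $M_{\mathfrak m}=\bigoplus M_{\Delta_i}$.

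An *exponent* of a representation is a word $(x_1,\dots,x_n)$ such that $\nu^{x_1}\otimes\dots\otimes\nu^{x_n}$ occurs in its minimal normalized Jacquet module. Let $\delta(\Delta)$ be the irreducible representation whose exponents are the orderings of $\Delta$ in which the target of each arrow comes before its source. Thus $\delta(\Sigma)=\mathbf 1_t$.

Fix a total order on segments such that $\operatorname{Ext}^1(M_\Delta,M_{\Delta'})=0$ for $\Delta\le\Delta'$. For $\Delta_1\le\dots\le\Delta_k$, the product $\delta(\Delta_1)\times\dots\times\delta(\Delta_k)$ has a unique irreducible quotient $L(\mathfrak m)$. This parametrizes the irreducible representations supported on $\Gamma$ (§3). For $t\le1$ it is the Langlands classification. In general it differs from it by Lusztig's piecewise linear bijection [Lu].

Put $S=M_\Sigma$ and $W=V\oplus S$. Define $\mathcal M_V\xleftarrow{\alpha}\mathcal X\xrightarrow{\beta}\mathcal M_W$ as follows.

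* If $t>0$, then $\mathcal X=\mathcal M_V$, $\alpha=\mathrm{id}$ and $\beta(M)=M\oplus S$.
* If $t=0$, then $\mathcal X=\{(M,v):v\in M_{-1/2},\ Nv=0\}$, and both maps forget $v$.

Put $\Phi=\beta_!\alpha^*$ and $\Psi=\alpha_!\beta^*$. Let $\mathcal I_{\mathfrak m}=\mathrm{IC}(\overline{\mathcal O}_{\mathfrak m})[-\dim\mathcal O_{\mathfrak m}]$, a complex of Hodge modules pure of weight $0$. For a complex $\mathcal K$ of mixed Hodge modules put
$$w_r(\mathcal K,\mathfrak m)=\sum_j\big[\operatorname{gr}^W_{j-r}{}^p\mathcal H^j\mathcal K:\mathrm{IC}(\overline{\mathcal O}_{\mathfrak m})\big].$$

**Theorem A.** *Let $m\ge n$. Let $\pi=L(\mathfrak m)$ and $\sigma=L(\mathfrak n)$ be representations of $G_n$ and $G_m$, with $\mathcal O_{\mathfrak m}\subset E_V$ and $\mathcal O_{\mathfrak n}\subset E_W$. For all $r$,*
$$[\Theta^r_{n,m}(\pi^\vee):\sigma]=w_r(\Psi\mathcal I_{\mathfrak n},\mathfrak m),\qquad [\Theta^r_{m,n}(\sigma):\pi^\vee]=w_r(\Phi\mathcal I_{\mathfrak m},\mathfrak n).$$
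*These lifts have no other composition factors.*

This follows from Theorem 4.1, which identifies the completed Iwahori–Hecke bimodule of $\omega_{n,m}$. A $K$-theoretic description of that bimodule was conjectured in [FH] and proved there for $n=1$. The idea that functoriality corresponds to restriction of sheaves goes back to [ABV]. Hazeltine [Ha] applied it to small theta lifts for $m\gg n$.

Let $P_{\mathfrak k,\mathfrak n}(q)=\sum_i\dim\mathcal H^{2i}(\mathcal I_{\mathfrak n})_{M_{\mathfrak k}}\,q^i$. These are Kazhdan–Lusztig polynomials of symmetric groups [He, KR]. Let $\bar P$ be the inverse matrix, and put $\operatorname{cd}\mathfrak m=\operatorname{codim}\mathcal O_{\mathfrak m}$.

Suppose $\mathfrak k$ has at most one segment beginning at $s$. If it has none, put $\mathfrak k^+=\mathfrak k+\Sigma$. If it has one, say $[s,b]$, and $t>0$, obtain $\mathfrak k^+$ by replacing it with $[1-s,b]$. In all remaining cases set $P_{\mathfrak k^+,\mathfrak n}=0$.

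**Theorem B.** *Keep the notation of Theorem A.*

1. *Suppose $L(x,\pi)$ and $L(x,\pi^\vee)$ have simple poles at $s$. Put $\ell=\operatorname{cd}\mathfrak m-\operatorname{cd}\mathfrak n$. Let $(-1)^rK_r$ be the coefficient of $q^{(\ell-r)/2}$ in $\sum_{\mathfrak k}\bar P_{\mathfrak m,\mathfrak k}P_{\mathfrak k^+,\mathfrak n}$. Then*
$$[\Theta^r_{n,m}(\pi^\vee):\sigma]=\begin{cases}[\mathbf 1_t\times\pi:\sigma]+K_1&r=0,\\ K_r+K_{r+1}&r>0.\end{cases}$$
2. *Suppose $t>0$, and $L(x,\sigma)$ and $L(x,\sigma^\vee)$ have at most simple poles at $1-s$. Put $\ell=\operatorname{cd}\mathfrak n-\operatorname{cd}(\mathfrak m+\Sigma)$. Let $(-1)^rK_r$ be the coefficient of $q^{(\ell-r)/2}$ in $\sum_{\mathfrak k}\bar P_{\mathfrak n,\mathfrak k+\Sigma}P_{\mathfrak k,\mathfrak m}$. Then*
$$[\Theta^r_{m,n}(\sigma):\pi^\vee]=K_r+K_{r-1}.$$

Ladders and balanced multisegments have at most simple poles. Kazhdan–Lusztig theory cannot be avoided here: every $\mu$-coefficient of a symmetric group is a multiplicity in a big theta lift (Corollary 5.1). I do not know whether the numbers in Theorem A can be expressed by Kazhdan–Lusztig polynomials when the poles have higher order.

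The next two theorems allow poles of any order. They are proved with Jacquet modules.

**Theorem C.** *Let $m\ge n$. Write an irreducible unitary $\pi$ as a product of Speh representations and complementary series. Then $\Theta^0_{n,m}(\pi)$ is reducible if and only if one of the Speh factors is $\mathbf 1_b$ with $b\ge t+2$ and $b\equiv t\pmod 2$. Otherwise $\Theta^0_{n,m}(\pi)\cong\mathbf 1_t\times\pi^\vee$.*

This proves [Wu, Conjecture 1.7].

**Theorem D.** *For all $n,m\ge0$, the projective dimension of $\omega_{n,m}$ as a smooth $G_n$-module is*
$$\max\{d\ge0:\ d(d+m-n+1)\le n\}.$$

This answers a question in [C+, §1.5].

## 2. The Kudla filtration

In this section $t$ may be negative. Let $Z(\mathfrak n)$ denote Zelevinsky's parametrization, so that $Z[a,b]$ is the character with exponent $(a,\dots,b)$. Let $\mathrm{Jac}_{k,\bullet}$ and $\mathrm{Jac}_{\bullet,k}$ be the normalized Jacquet functors with first, respectively last, block $G_k$.

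If $y-x+1=t$, put
$$T^{x,y}_r(\pi)=\nu^cH_r(G_n,\omega_{n,n+t}\otimes\nu^{-c}\pi),\qquad c=(x+y)/2 .$$
This is zero if $n+t<0$. We abbreviate $T=T^{1-s,s-1}$, so that $T_r(\pi)=\Theta^r_{n,m}(\pi^\vee)$.

**Lemma 2.1.**

(a) *$T^{x,y}_*(\pi_1\times\pi_2)$ is the homology of a finitely filtered complex whose graded pieces have homology*
$$T_*^{x,y+k}(\pi_1)\times H_*\big(G_k,\ Z[y+1,y+k]^{-1}\otimes\mathrm{Jac}_{\bullet,k}\pi_2\big),\qquad k\ge0 .$$
*The piece $k=0$ is a subcomplex.*

(b) *The same holds with the terms*
$$H_*\big(G_k,\ Z[x-k,x-1]^{-1}\otimes\mathrm{Jac}_{k,\bullet}\pi_1\big)\times T_*^{x-k,y}(\pi_2).$$

(c) *$T_r^{x,y}$ commutes with taking the generalized $\nu^a$-component of $\mathrm{Jac}_{\bullet,1}$ if $a\ne y$, and of $\mathrm{Jac}_{1,\bullet}$ if $a\neq x$.*

*Proof.* This is Kudla's filtration [Mi, §3]; we recall the computation. By twisting, assume $c=0$. Let $\pi_2$ be a representation of $G_h$. By Shapiro's lemma, we must compute the homology of $G_{n-h}\times G_h$ with coefficients in $\mathrm{Jac}_{\bullet,h}\,\omega_{n,m}\otimes\pi_1\otimes\pi_2$.

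Filter by the rank $h-k$ of the last $h$ rows. For $k=0$, evaluate at matrices with last rows $(0,g)$ and integrate over the block above $g$. This identifies the piece with
$$\operatorname{Ind}_{G_{m-h}\times G_h}^{G_m}\big(\omega_{n-h,m-h}\otimes\mathcal S(G_h)\big).$$
In general the piece is induced from $G_{h-k}\times G_k$ and the matrices whose last $k$ rows vanish. After normalization, $G_k$ acts there by $\nu^{-(t+k)/2}=Z[s,s+k-1]^{-1}$. The remaining factor is the open piece of $\omega_{n-k,m}\otimes(\nu^{-k/2}\boxtimes\nu^{k/2})$. This proves (a).

Fourier transform identifies $\omega_{n,m}$ with $\omega_{m,n}$. Filtering the latter by the rank of the first columns gives (b).

For (c), use these two filtrations for $G_m$, with $h=1$. On the closed piece $G_1$ acts by $\nu^{s-1}$, respectively $\nu^{1-s}$. ∎

Taking $\pi_1=\mathbf 1_0$ gives the rank filtration of $T_*(\pi)$, with terms
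$$Z[1-s,s+k-1]\times H_*\big(G_k,\ Z[s,s+k-1]^{-1}\otimes\mathrm{Jac}_{\bullet,k}\pi\big),\qquad k\ge\max(0,-t).\tag{2.1}$$
So $T_r$ preserves finite length. It adds the cuspidal support of $\mathbf 1_t$ if $t\ge0$, and removes that of $\mathbf 1_{-t}$ otherwise. The same filtration shows that $\omega_{n,m}^K$ is finitely generated over $G_n$ for every compact open $K\subset G_m$.

An irreducible $\pi$ is a product $\pi'\times\pi_0$, where $\pi_0$ is supported on $\Gamma$ and the support of $\pi'$ avoids $\nu^\Gamma$. By (b), $T_r(\pi)=\pi'\times T_r(\pi_0)$. From now on all irreducible representations are supported on $\Gamma$ unless stated otherwise.

## 3. Hecke algebras and sheaves

In §§3–5 we assume $t\ge0$. We use mixed Hodge modules on quotient stacks [Tu]. A *twist* means $[2j](j)$. Twists do not change $w_r$, and we usually suppress them.

We write $\operatorname{Hom}^*$ for graded morphisms of the underlying constructible complexes. It carries a mixed Hodge structure. We call it *Tate* if it vanishes in odd degrees and has type $(j,j)$ in degree $2j$. Scalars are extended to $\mathbb C$ when we compare with representations.

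Let $\mathcal K_1\star\mathcal K_2$ be Lusztig's induction, with $\mathcal K_1$ on the quotient and $\mathcal K_2$ on the subobject. Put
$$\mathcal L_V=\bigoplus\mathcal I_{[x_1]}\star\dots\star\mathcal I_{[x_n]},\qquad R_V=\operatorname{End}^*(\mathcal L_V),\qquad \mathbb H(\mathcal K)=\operatorname{Hom}^*(\mathcal K,\mathcal L_V),$$
where the sum is over all words of content $\dim V$. We use three known facts.

* **(F1)** $\mathcal L_V$ is a sum of twists of the $\mathcal I_{\mathfrak m}$, and each occurs. Their stalks and costalks are Tate [Lu].
* **(F2)** $R_V$ is the Khovanov–Lauda–Rouquier algebra, compatibly with induction [VV]. It is finite over $H^*(BG_V)$ and has finite global dimension [Ka].
* **(F3)** The completion of $R_V$ is isomorphic to the Iwahori–Hecke algebra of $G_n$ completed at the cuspidal support $\dim V$, compatibly with induction [BK, Ro]. On the summand of a word $(x_j)$, the $j$th Bernstein generator is $\nu^{x_j}(\varpi_D)(1+\xi_j)$. Here $\xi_j$ is the Chern class of the $j$th factor, with a fixed choice of sign.

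We identify representations with their modules of Iwahori-fixed vectors. There is a natural isomorphism
$$\mathbb H(\mathcal K_1)\times\mathbb H(\mathcal K_2)\cong\mathbb H(\mathcal K_1\star\mathcal K_2).\tag{3.1}$$
Indeed, both sides are cohomological functors, and the natural map is bijective for the generators $\mathcal L_{V_i}$.

### Standard families

Let $j_{\mathfrak m}:B\operatorname{Aut}M_{\mathfrak m}\to\mathcal M_V$ be the inclusion. Let $\kappa_{\mathfrak m}:B\mathbb G_m^k\to\mathcal M_V$ be given by the torus scaling the $k$ summands of $M_{\mathfrak m}$. Put
$$A=H^*(B\mathbb G_m^k)=\mathbb C[u_1,\dots,u_k],\qquad B=H^*(B\operatorname{Aut}M_{\mathfrak m}),$$
$$Y_{\mathfrak m}=\mathbb H(j_{\mathfrak m!}\mathbb Q),\qquad X_{\mathfrak m}=\mathbb H(\kappa_{\mathfrak m!}\mathbb Q)=Y_{\mathfrak m}\otimes_BA .$$
Both $A$ and $Y_{\mathfrak m}$ are free over $B$, and $\kappa_{\mathfrak m!}\mathbb Q$ is a sum of twists of $j_{\mathfrak m!}\mathbb Q$.

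For one segment, $X_\Delta$ has one copy of $\mathbb C[u]$ for each composition series of $M_\Delta$, and every $\xi_j$ acts by $u$. Its completion is therefore the formal family of unramified twists of $\delta(\Delta)$.

If $\Delta_1\le\dots\le\Delta_k$, every filtration with successive quotients $M_{\Delta_1},\dots,M_{\Delta_k}$, read from the top, splits. Its automorphism group is an extension of $\mathbb G_m^k$ by a unipotent group. Hence
$$\kappa_{\mathfrak m!}\mathbb Q\cong\kappa_{\Delta_1!}\mathbb Q\star\dots\star\kappa_{\Delta_k!}\mathbb Q,\qquad X_{\mathfrak m}\cong X_{\Delta_1}\times\dots\times X_{\Delta_k}.\tag{3.2}$$

Let $\mathcal C$ be the class of iterated extensions of twists of the $j_{\mathfrak m!}\mathbb Q$. By (F1) it contains $\mathcal L_V$ and all $\mathcal I_{\mathfrak m}$.

**Lemma 3.1.** *Let $\mathbb F=\operatorname{Hom}^*(-,\mathcal G)$, and suppose every $\mathbb F(\kappa_{\mathfrak m!}\mathbb Q)$ is Tate. For $\mathcal K\in\mathcal C$, the module $\mathbb F(\mathcal K)$ is Tate, and the composition map $\mathbb F(\mathcal L_V)\otimes_{R_V}\mathbb H(\mathcal K)\to\mathbb F(\mathcal K)$ is bijective.*

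*Proof.* Both $\mathbb F$ and $\mathbb H$ take Tate values on the $j_{\mathfrak m!}\mathbb Q$, hence on $\mathcal C$. They therefore turn triangles in $\mathcal C$ into short exact sequences. By a diagram chase, bijectivity is preserved under extensions.

The map is bijective for $\mathcal I_{\mathfrak m}$. In the triangle $j_{\mathfrak m!}\mathbb Q\to\mathcal I_{\mathfrak m}\to\mathcal K'$, the object $\mathcal K'$ is built from smaller orbits. Induction and right exactness give bijectivity for $j_{\mathfrak m!}\mathbb Q$. ∎

This triangle also shows that the indecomposable projective $\mathbb H(\mathcal I_{\mathfrak m})$ surjects onto $Y_{\mathfrak m}$. So $X_{\mathfrak m}/(u_1,\dots,u_k)$ has a simple head $L(\mathfrak m)$. It occurs only once, because $\operatorname{Hom}^*(j_{\mathfrak m!}\mathbb Q,\mathcal I_{\mathfrak m})=B$.

**Lemma 3.2.** *If $\mathbb H(\mathcal K)$ is Tate, then $w_r(\mathcal K,\mathfrak m)$ is the number of shifts of $\mathbb H(\mathcal I_{\mathfrak m})$ in the $r$th term of the minimal graded projective resolution of $\mathbb H(\mathcal K)$. It is zero for $r<0$.*

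*Proof.* Hodge classes lift to morphisms of complexes of mixed Hodge modules, since $\operatorname{Ext}^{\ge2}$ vanishes for mixed Hodge structures. So the projective cover of $\mathbb H(\mathcal K)$ comes from a triangle $\mathcal K\to\mathcal P\to\mathcal K'$, where $\mathcal P$ is a sum of twists of the $\mathcal I_{\mathfrak m}$. Then $\mathbb H(\mathcal K')$ is the first syzygy, and it is Tate.

We induct on the projective dimension. We prove in addition that $\mathcal K\to\mathcal P$ is an isomorphism on each $\operatorname{gr}^W_j{}^p\mathcal H^j$. If $\mathbb H(\mathcal K')=0$, then $\mathcal K'=0$ and everything is clear.

Otherwise let $\mathcal K'\to\mathcal P'$ be the next cover. By minimality, no component of $\mathcal P\to\mathcal P'$ between indecomposable summands is an isomorphism. So this map vanishes on perverse cohomology. Since ${}^p\mathcal H^j\mathcal P$ is pure of weight $j$, the induction hypothesis and strictness show that ${}^p\mathcal H^j\mathcal P\to{}^p\mathcal H^j\mathcal K'$ is zero. We obtain exact sequences
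$$0\to{}^p\mathcal H^{j-1}\mathcal K'\to{}^p\mathcal H^j\mathcal K\to{}^p\mathcal H^j\mathcal P\to0,$$
which give both assertions. ∎

From here to the end of the proof of Theorem 4.1, all rings and modules are completed, without change of notation.

Let $\epsilon_{\mathfrak m}\in B$ be the Euler class of the normal space $\operatorname{Ext}^1(M_{\mathfrak m},M_{\mathfrak m})$. Indecomposables have no self-extensions, so $\epsilon_{\mathfrak m}$ is a product of differences $u_i-u_j$ with $i\ne j$.

**Lemma 3.3.** *Let $C$ be a right $R_V$-module such that $\epsilon_{\mathfrak m}$ acts injectively on $C\otimes X_{\mathfrak m}$ for every $\mathfrak m$. If $c\in C$ satisfies $c\otimes X_{\mathfrak m}=0$ for every $\mathfrak m$, then $c=0$.*

*Proof.* Since $A$ is free over $B$, we may replace $X_{\mathfrak m}$ by $Y_{\mathfrak m}$. We use the filtration of $R_V$ by supports (compare [Ka]). List the orbits so that each initial union $U_i$ is open. Let $J_i$ be the kernel of $R_V\to\operatorname{End}^*(\mathcal L_V|_{U_i})$.

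Let $j$, $Y$ and $\epsilon$ belong to the $i$th orbit, and put $Y'=\operatorname{Hom}^*(j^*\mathcal L_V,\mathbb Q)$. By parity,
$$J_{i-1}/J_i=\operatorname{Hom}^*(j^*\mathcal L_V,j^!\mathcal L_V)=Y\otimes_BY'.$$
The ideal $J_i$ kills $Y$. The quotient $J_{i-1}/J_i$ acts on $Y$ through the map $Y'\to\operatorname{Hom}_B(Y,B)$ induced by $j^!\to j^*$. The Gysin morphism gives a map in the opposite direction, and the composite on $Y'$ is $\epsilon$. Hence the composite
$$(C\otimes Y)\otimes_BY'\twoheadrightarrow CJ_{i-1}/CJ_i\to\operatorname{Hom}_B(Y,C\otimes Y)$$
is injective. So the second arrow is injective, and $c\in CJ_{i-1}$ implies $c\in CJ_i$. The last $J_i$ is zero. ∎

## 4. The Weil bimodule

Let $\omega$ be the space of vectors in $\omega_{n,m}$ fixed by both Iwahori subgroups. Make it a right module on the $G_n$ side using $g\mapsto g^{-1}$, and extend scalars on that side to $R_V$. Define the $(R_W,R_V)$-bimodule
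$$\Omega=\operatorname{Hom}^*(\Phi\mathcal L_V,\mathcal L_W).$$
It is finitely generated over both $H^*(BG_V)$ and $H^*(BG_W)$, so its two completions agree.

**Theorem 4.1.** *The bimodules $\omega$ and $\Omega$ are isomorphic.*

*Proof.* We embed both in one localized bimodule and compare them on standard families.

**Step 1: values on standard families.** Cut the ordered multisegment as $\mathfrak m=\mathfrak m'+\mathfrak m''$, so that the initial part $\mathfrak m'$ contains all segments beginning at $s$, and $\mathfrak m''$ contains all segments ending at $-s$. For $t>0$ we cut at the position of $\Sigma$. This works because $\operatorname{Ext}^1(S,M_{[s,b]})$ and $\operatorname{Ext}^1(M_{[a,-s]},S)$ are nonzero. For $t=0$ such a cut exists because $\operatorname{Ext}^1(M_{[a,-1/2]},M_{[1/2,b]})\ne0$.

We claim that there are $A$-linear isomorphisms
$$\omega\otimes X_{\mathfrak m}\ \cong\ \Lambda_{\mathfrak m}:=X_{\mathfrak m'}\times\mathbf 1_t\times X_{\mathfrak m''}\ \cong\ \Omega\otimes X_{\mathfrak m}.\tag{4.1}$$

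Suppose $\Delta$ does not begin at $s$. In an exponent of $\delta(\Delta)$, a letter $s$ is then followed later by $s-1$. So no final subword has support $[s,s+k-1]$ with $k>0$. Apply Lemma 2.1(a) to universal unramified twists and complete. The terms with $k>0$ vanish because the cuspidal supports differ. Thus $X_\Delta$ pulls out of $T$ on the right. Likewise, by (b), it pulls out on the left if $\Delta$ does not end at $-s$. This proves the first isomorphism.

For $t>0$, let $\mathcal W$ be the $!$-pushforward of $\mathbb Q$ from a point mapping to $S$. Then $\mathbb H(\mathcal W)=\mathbf 1_t$, and the argument for (3.2) gives
$$\Phi\kappa_{\mathfrak m!}\mathbb Q\cong\kappa_{\mathfrak m'!}\mathbb Q\star\mathcal W\star\kappa_{\mathfrak m''!}\mathbb Q .$$
For $t=0$ this holds with $\mathcal W$ the unit, since the fibre of $\alpha$ over $M_{\mathfrak m}$ is a vector space. By (3.1), Lemma 3.1 applies to $\mathcal G=\alpha_*\beta^!\mathcal L_W$. It gives the second isomorphism, and shows that $\Omega$ is Tate.

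**Step 2: comparison maps.** Put $\Xi=\mathbf 1_t\times R_V$. Let $z\in R_V$ be the Euler class of the tautological bundle $M_s$. It is central, and it acts on $X_{\mathfrak m}$ by $\prod_{s\in\Delta_j}u_j$. Up to a unit, it is the element of the Bernstein centre acting on $\chi_1\times\dots\times\chi_n$ by $\prod_j(\chi_j(\varpi_D)-\nu^s(\varpi_D))$.

The matrices of full rank give an injection $\iota:\Xi\to\omega$. It becomes bijective after inverting $z$, because $z$ kills the terms of (2.1) with $k>0$.

Now enlarge $\mathcal X$ to a correspondence $\widetilde{\mathcal X}$ carrying a section $\eta$ of $M_s$.

* For $t=0$, drop the condition $Nv=0$ and put $\eta=Nv$.
* For $t>0$, let $\widetilde{\mathcal X}=\{(M,\eta):\eta\in M_s\}$. Send $(M,\eta)$ to $M\oplus S$, modified so that the arrow $s-1\to s$ takes the generator of $S_{s-1}$ to $\eta$.

For $t>0$, the stack $\widetilde{\mathcal X}$ classifies extensions $0\to M\to M'\to S\to0$ together with a lift of that generator. Indeed, the reversed arrows propagate such a lift to a graded splitting. The lifts form an affine space. So in both cases the associated functor is $\widetilde\Phi\cong\mathcal W\star(-)$, and $\mathbb H(\widetilde\Phi\mathcal L_V)=\Xi$.

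The zero locus of $\eta$ is $\mathcal X$. We obtain a triangle $\Phi^\circ\to\widetilde\Phi\to\Phi$, where $\Phi^\circ$ is defined by the locus $\eta\neq0$. This gives a bimodule map $\gamma:\Omega\to\Xi$. The Euler class $z$ vanishes where $\eta\ne0$, so it kills the kernel and cokernel of $\gamma$. By Lemma 3.1, the same holds for $\gamma_{\mathfrak m}=\gamma\otimes X_{\mathfrak m}$. Put $\iota_{\mathfrak m}=\iota\otimes X_{\mathfrak m}$.

**Step 3: under (4.1), $\gamma_{\mathfrak m}\iota_{\mathfrak m}$ is $z$ times a unit of $A$.** Over the fraction field of $A$, the module $\mathbf 1_t\times X_{\mathfrak m}$ is generated by a one-dimensional weight space. So its $A$-linear endomorphisms are scalars, and $\gamma_{\mathfrak m}\iota_{\mathfrak m}$ is a nonzero element $b\in A$.

*Suppose $t>0$.* Reduce modulo $(u_1,\dots,u_k)$. By (2.1), in every exponent of the cokernel of $\iota_{\mathfrak m}$, some $s-1$ comes before some $s$. But $\Lambda_{\mathfrak m}$ has an exponent in which every $s$ comes before every $s-1$, obtained by shuffling exponents of its factors. Hence some matrix entry of $\iota_{\mathfrak m}$ is a unit. Since $z\gamma_{\mathfrak m}^{-1}=(z/b)\iota_{\mathfrak m}$ has entries in $A$, we conclude that $b$ divides $z$.

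Conversely, let $s\in\Delta_j$, and let $l_j\subset V_s$ be the corresponding coordinate line. The complex $\Phi^\circ\kappa_{\mathfrak m!}\mathbb Q$ is the pushforward of $\mathbb Q$ from $[(V_s\smallsetminus0)/\mathbb G_m^k]$. After applying $\mathbb H$, the contribution of $V_s\smallsetminus l_j$ is killed by $z/u_j$. The contribution of $l_j\smallsetminus0$ is a nonzero free $A/(u_j)$-module, by (F1). So $\gamma_{\mathfrak m}$ is not an isomorphism at the prime $(u_j)$, and $u_j$ divides $b$. As $z$ is squarefree, the claim follows.

*Suppose $t=0$.* Write $\Delta_j=[a_j,b_j]$. Both maps are now scalars. The map $\gamma_{\mathfrak m}$ is the Euler class of $V_{-1/2}/\ker N$. Up to sign, this is the product of the $u_j$ with $\pm\frac12\in\Delta_j$.

To compute $\iota_{\mathfrak m}$, take the sign-isotypic component for the finite Hecke algebra. It has rank one on $X_{\mathfrak m}$, and it kills the pieces of the rank filtration of corank at least $2$. So $A/(\iota_{\mathfrak m})$ is the module of $G_1$-coinvariants of the sign component of $\nu^{-1/2}\otimes\mathrm{Jac}_{\bullet,1}X_{\mathfrak m}$.

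By the geometric lemma, this component is free, with one basis vector for each segment. The element $\varpi_D$ acts triangularly, with diagonal entries $\nu^{a_j-1/2}(\varpi_D)(1+u_j)$. Comparing Fitting ideals shows that $\iota_{\mathfrak m}$ is a unit times $\prod_{a_j=1/2}u_j$. The claim follows again.

**Step 4: conclusion.** Each $\Lambda_{\mathfrak m}$ is free over $A$. By Lemma 3.3, neither $\omega$ nor $\Omega$ has $z$-torsion. So $z\iota^{-1}$ and $\gamma$ embed them as sub-bimodules of $\Xi[1/z]$. By Step 3, both determine the same lattice $\Lambda'_{\mathfrak m}=\gamma_{\mathfrak m}(\Lambda_{\mathfrak m})$ in $\Xi[1/z]\otimes X_{\mathfrak m}$.

Let $C$ be the quotient of $\Xi[1/z]$ by either image. Then $C\otimes X_{\mathfrak m}=\Lambda'_{\mathfrak m}[1/z]/\Lambda'_{\mathfrak m}$. The element $\epsilon_{\mathfrak m}$ is prime to $z$, so it acts injectively on this module. By Lemma 3.3, both images equal
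$$\{f\in\Xi[1/z]:\ f\otimes X_{\mathfrak m}\subset\Lambda'_{\mathfrak m}\text{ for all }\mathfrak m\}.\qquad\blacksquare$$

**Remark 4.2.** By (4.1), $T_0(L(\mathfrak m))$ is a quotient of the standard module of $\mathfrak m+\Sigma$. So its unique irreducible quotient occurs only once. This recovers [Wu, Theorem 1.2] for $m\ge n$.

*Proof of Theorem A.* The last assertion follows from (2.1). By Theorem 4.1 and flatness of completion, the Iwahori-fixed vectors of the two lifts are
$$\operatorname{Tor}^{R_V}_r(\Omega,L(\mathfrak m))\qquad\text{and}\qquad\operatorname{Tor}^{R_W}_r(L(\mathfrak n)^*,\Omega).$$
Let $e_{\mathfrak m}$ and $e_{\mathfrak n}$ be projectors onto single summands $\mathcal I_{\mathfrak m}$ and $\mathcal I_{\mathfrak n}$. The required multiplicities are
$$\dim\operatorname{Tor}_r(e_{\mathfrak n}\Omega,L(\mathfrak m))\qquad\text{and}\qquad\dim\operatorname{Tor}_r(L(\mathfrak n)^*,\Omega e_{\mathfrak m}).$$
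We have $\Omega e_{\mathfrak m}=\mathbb H(\Phi\mathcal I_{\mathfrak m})$. By adjunction and Verdier duality, $e_{\mathfrak n}\Omega=\operatorname{Hom}^*(\Psi\mathcal I_{\mathfrak n},\mathbb D\mathcal L_V)$. Both modules are Tate. Now apply Lemma 3.2, whose proof works equally for $\mathbb D\mathcal L_V$. ∎

## 5. Kazhdan–Lusztig formulas

We first translate the hypotheses of Theorem B. The pole orders in (1) are
$$\dim\ker(V_{-s}\to V_{1-s})\qquad\text{and}\qquad\dim\operatorname{coker}(V_{s-1}\to V_s),$$
computed on $M_{\mathfrak m}$. Those in (2) are $\dim\ker(W_{s-1}\to W_s)$ and $\dim\operatorname{coker}(W_{-s}\to W_{1-s})$, computed on $M_{\mathfrak n}$. The latter two equal $\dim\operatorname{Hom}(S,M_{\mathfrak n})$ and $\dim\operatorname{Hom}(M_{\mathfrak n},S)$.

For the Langlands orientation these descriptions of the pole orders are immediate. Fourier transform along the reversed arrows preserves the summand of $\mathcal L_V$ attached to each word [Lu]. It therefore matches the sheaves attached to the same simple module. It also preserves rank conditions on the other arrows, so the descriptions hold for $Q$.

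Next let $\mathcal K$ be a complex on an open subset of $E_V$ meeting $\mathcal O_{\mathfrak m}$, whose perverse constituents are IC sheaves of orbits. Let $\chi_{\mathfrak k}(q)$ be the weight polynomial of its stalk on $\mathcal O_{\mathfrak k}$, and put $d_{\mathfrak m}=\dim\mathcal O_{\mathfrak m}$. Expanding its class in the $\mathcal I_{\mathfrak k}$ gives
$$\sum_{\mathfrak k}\bar P_{\mathfrak m,\mathfrak k}\chi_{\mathfrak k}=\sum_{j,r}(-1)^{j-d_{\mathfrak m}}\big[\operatorname{gr}^W_{j-r}{}^p\mathcal H^j\mathcal K:\mathrm{IC}(\overline{\mathcal O}_{\mathfrak m})\big]\,q^{(j-d_{\mathfrak m}-r)/2}.\tag{5.1}$$

*Proof of Theorem B(1).* Pull $\mathcal I_{\mathfrak n}$ back to $\widetilde{\mathcal X}$, and take its $!$-pushforward along $(M,\eta)$. This gives a complex $\mathcal F$ on $E_V\times V_s$, equivariant under scaling of $\eta$ and under translation of $\eta$ by $NV_{s-1}$.

Its restriction to $\eta=0$ is $\Psi\mathcal I_{\mathfrak n}$. Let $\mathcal P$ be its $!$-pushforward to $E_V$. The proof of Theorem A, applied to the right-projective bimodule $\Xi$, shows that $\mathcal P$ is pure of weight $0$ and $w_0(\mathcal P,\mathfrak m)=[\mathbf 1_t\times\pi:\sigma]$.

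Fix $N_0\in\mathcal O_{\mathfrak m}$. Choose $\eta_0\in V_s$, a subspace $V'\subset V_{s-1}$, and a neighbourhood $U$ of $N_0$ on which $(\eta_0,N):\mathbb C\oplus V'\to V_s$ is bijective. Put $\mathcal K=\mathcal F|_{U\times\{\eta_0\}}$ and $k_r=w_r(\mathcal K,\mathfrak m)$. Equivariance gives, up to twist, a triangle on $U$:
$$\mathcal K[-1]\oplus\mathcal K(-1)[-2]\longrightarrow\mathcal P\longrightarrow\Psi\mathcal I_{\mathfrak n}.$$
All terms have weights $\le0$. Taking weight-graded pieces of the long exact perverse cohomology sequence gives
$$w_0(\Psi\mathcal I_{\mathfrak n},\mathfrak m)=w_0(\mathcal P,\mathfrak m)-k_0+(k_0+k_1),$$
$$w_r(\Psi\mathcal I_{\mathfrak n},\mathfrak m)=k_r+k_{r+1}\qquad(r>0).$$
It remains to prove that $k_r=K_r$ for $r>0$. Put $d=\dim E_V-\operatorname{cd}\mathfrak n$, so that $d-d_{\mathfrak m}=\ell$.

If $t=0$, then $\dim V_{-1/2}=\dim V_{1/2}$. The complex $\mathcal K$ is the extension by zero of $\mathcal I_{\mathfrak n}$ from the locus where $N:V_{-1/2}\to V_{1/2}$ is invertible. This open embedding is affine, so $\mathcal K$ lies in perverse degree $d$.

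If $t>0$, choose $\phi\in V_{-s}^*$ nonzero on $\ker N_0$. Map $U\times\mathbb A^2$ to $\mathcal M_W$ by giving $M\oplus S$ the extra components $c_1\eta_0:S_{s-1}\to V_s$ and $c_2\phi:V_{-s}\to S_{1-s}$. These two directions span $\operatorname{Ext}^1(S,M_{\mathfrak m})\oplus\operatorname{Ext}^1(M_{\mathfrak m},S)$. So the map is smooth at $(N_0,0,0)$. After shrinking $U$ and using the action of $\operatorname{Aut}S$, it is smooth along $U\times\mathbb A^1\times0$.

Near that locus, the pullback of $\mathcal I_{\mathfrak n}$ is pure and lies in perverse degree $d+2$. By equivariance, its restriction to $c_1=1$ is pure and lies in degree $d+1$. Restricting further to the divisor $c_2=0$ gives $\mathcal K$. Simple summands supported on this divisor stay pure in degree $d+1$. All others land in degree $d$.

In both cases $\mathcal K$ has stalk polynomials $P_{\mathfrak k^+,\mathfrak n}$, by construction. In (5.1), the powers of $q$ below $\ell/2$ come only from $j=d$. Their exponents are integers, so the sign is $(-1)^\ell=(-1)^r$. Hence $k_r=K_r$ for $r>0$. ∎

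*Proof of Theorem B(2).* The map $\beta$ is a $\mathbb G_m$-torsor followed by $\bar\beta:\mathcal M_V\times B\mathbb G_m\to\mathcal M_W$. The map $\bar\beta$ is affine, since $G_V\times\mathbb G_m$ is reductive. Its fibre over $M'$ is the set of decompositions $M'=M\oplus S'$ with $S'\cong S$.

Restrict to the open set where $\operatorname{Hom}(S,M')$ and $\operatorname{Hom}(M',S)$ have dimension at most one. It contains $\mathcal O_{\mathfrak n}$, and there the fibres have at most one point. So $\bar\beta_!$ is t-exact there [BBD, 4.1.3].

Thus $\mathcal K=\bar\beta_!\mathcal I_{\mathfrak m}$ lies in the single perverse degree $\dim\mathcal O_{\mathfrak m+\Sigma}$. Its stalk polynomial is $P_{\mathfrak k,\mathfrak m}$ on $\mathcal O_{\mathfrak k+\Sigma}$ and zero on other orbits. By (5.1), $w_r(\mathcal K,\mathfrak n)=K_r$. The outer terms of the Gysin triangle
$$\mathcal K[-1]\to\Phi\mathcal I_{\mathfrak m}\to\mathcal K(-1)[-2]$$
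are the perverse truncations of the middle term. So $w_r(\Phi\mathcal I_{\mathfrak m},\mathfrak n)=K_{r-1}+K_r$. ∎

**Corollary 5.1.** *Let $m=n$, and let $\pi$ be as in Theorem B(1). Let $\mu(\mathfrak m,\mathfrak n)$ be the coefficient of $q^{(\ell-1)/2}$ in $P_{\mathfrak m,\mathfrak n}$. Then*
$$[\Theta^0_{n,n}(\pi^\vee)]=[\pi]+\sum_{\mathfrak n}\mu(\mathfrak m,\mathfrak n)[L(\mathfrak n)],$$
*where $\mathfrak n$ runs over multisegments with no segment beginning at $1/2$. Every coefficient $\mu(x,w)$ with $x<w$ in a symmetric group is such a multiplicity. In particular, big theta lifts need not be multiplicity free.*

*Proof.* If $\mathfrak n$ has a segment beginning at $1/2$, so does every $\mathfrak k$ in its closure, and $K_1=0$.

Otherwise $\sum_{\mathfrak k}\bar P_{\mathfrak m,\mathfrak k}P_{\mathfrak k,\mathfrak n}=0$. So the sum in Theorem B is $-P_{\mathfrak m,\mathfrak n}$, minus some terms with $\mathfrak k$ strictly between $\mathfrak m$ and $\mathfrak n$. These terms have degree at most $(\ell-2)/2$. Hence $K_1=\mu(\mathfrak m,\mathfrak n)$.

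Now let $x<w$ in $S_k$. Deleting a common last entry does not change $\mu(x,w)$, so assume $x(k)>w(k)=j$. Put $b_i=i-j-\frac12$ and $a_k=\frac12$, and choose $a_1<\dots<a_{k-1}\le b_1$ in $\Gamma$. Put $\mathfrak m_v=\sum_i[a_i,b_{v(i)}]$ for $v=x,w$.

Then $L(\mathfrak m_x)$ has simple poles, and the last segment of $\mathfrak m_w$ is empty. By [He], $\mu(\mathfrak m_x,\mathfrak m_w)=\mu(x,w)$. These coefficients can exceed $1$ by [MW]. ∎

## 6. Unitary representations

Say that $[a,b]$ *precedes* $[a',b']$ if $a<a'\le b+1\le b'$. Let $\varepsilon_x(\pi)$ be the largest number of consecutive letters $x$ with which an exponent of $\pi$ ends. We use two standard facts [Ze, LM].

* **(Z1)** The representation $Z(\sum\mathfrak n_i)$ occurs once in $Z(\mathfrak n_1)\times\dots\times Z(\mathfrak n_k)$. The multisegment of any other constituent arises by repeatedly replacing $[a,b]+[a',b']$, where the first precedes the second, by $[a,b']+[a',b]$.
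* **(Z2)** Match as many segments of $\mathfrak n$ ending at $x$ as possible with distinct segments ending at $x-1$ that precede them. The number left unmatched is $\varepsilon_x(Z(\mathfrak n))$. The mirror statement holds for initial letters.

The Speh representations supported on $\Gamma$ are
$$U(a,p)=Z\Big(\sum_{j=0}^{a-1}[-p-j,\ p+a-1-j]\Big),\qquad p\in\Gamma,\quad a\ge1,\quad a+2p\ge1 .$$
Their Jacquet modules are obtained by shortening segments at the upper end, keeping the upper endpoints strictly ordered [KL]. In particular, every exponent ends in $p$. Note that $U(1,p)=\mathbf 1_{2p+1}$.

**Proposition 6.1.** *Let $t\ge0$ and $x=1-s$. Let $\pi=\prod_i U(a_i,p_i)$, with all $a_i\ge2$ and all $p_i\ge s$. For $y\in\Gamma$ with $s-1\le y\le\min p_i$, we have $T_0^{x,y}(\pi)\cong Z[x,y]\times\pi$.*

*Proof.* The representation $\pi$ is irreducible, being unitarily induced. So is $\theta=Z[x,y]\times\pi$, since $[x,y]$ is contained in every segment of $\pi$. By [Mi], $\theta$ is the unique irreducible quotient of $T_0^{x,y}(\pi)$. It occurs once, by Remark 4.2. We show by induction on the number of factors that there is no other constituent. The case of no factors is clear.

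Write $\pi=\pi_1\times U(a,p)$ with $p=\min p_i$, and apply Lemma 2.1(a) in degree zero. By induction the term $k=0$ is $\theta$. A term with $k>0$ requires $y+k=p$, so we may assume $y<p$. By induction this term is
$$\Pi=Z[x,p]\times\pi_1\times U',$$
where $U'$ is obtained from $U(a,p)$ by shortening the segment ending at $p$ so that it ends at $y$.

If this term contributes nothing, we are done. Otherwise its contribution is a nonzero quotient of $T_0^{x,y}(\pi)$, so $\theta$ occurs in $\Pi$. Let $Z(\mathfrak n)$ be a common constituent of $\Pi$ and $T_0^{x,y}(\pi)$.

Let $h$ and $h'$ be the numbers of $i$ with $p_i=p$ and with $p_i=p+1$. By (Z1), $\mathfrak n$ has $h$ segments ending at $p$ and $h+h'$ ending at $p+1$. Among the segments of the factors of $\Pi$, the largest lower endpoint is $x$, and the only upper endpoint below $p$ is $y$. So the operations in (Z1) either leave $[x,p]$ unchanged or turn it into $[x,y]$, which may be empty.

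In the first case, $[x,p]$ precedes no segment. By (Z2), $\varepsilon_{p+1}(Z(\mathfrak n))\ge h'+1$. But Lemma 2.1(c) gives $\varepsilon_{p+1}(Z(\mathfrak n))\le\varepsilon_{p+1}(\pi)=h'$, a contradiction.

In the second case $Z(\mathfrak n)=Z[x,y]\times Z(\mathfrak n')$. The least upper endpoint of $\mathfrak n'$ is $p$, and the $h$ segments ending there all contain $[y+1,p]$. So $Z(\mathfrak n)$ has an exponent ending in the word
$$(y+1)^h(y+2)^h\cdots p^h .$$
Count such exponents with multiplicity. In $\Pi$, only $Z[x,p]$ and the $h-1$ factors of $\pi_1$ with $p_i=p$ can supply these final letters. Each supplies each letter at most once, so each must supply all of $[y+1,p]$. In $\theta$, the same holds for the $h$ factors with $p_i=p$. The factors that remain after removing these letters are the same for $\Pi$ and for $\theta$.

So $\theta$ accounts for all such exponents of $\Pi$, and $Z(\mathfrak n)=\theta$. ∎

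*Proof of Theorem C.* By the classification of the unitary dual [Ta, BHLS], the part of $\pi$ supported on $\Gamma$ is a self-dual product $\prod U(a_i,p_i)$, and unitary induction is irreducible. Factors with $p_i<s$ pull out of $T$ by Lemma 2.1(a). If all remaining factors have $a_i\ge2$, Proposition 6.1 with $y=s-1$ gives $T_0(\pi)=\mathbf 1_t\times\pi$.

Otherwise $\pi=\pi_1\times\mathbf 1_b$ with $b$ as in the theorem. By [Dr] (or [C+] for $D=F$), $T_0(\mathbf 1_b)$ consists of $\mathbf 1_t\times\mathbf 1_b$ and one more constituent. For a generic unramified character $\chi$, we have $T_0(\chi\pi_1\times\mathbf 1_b)=\chi\pi_1\times T_0(\mathbf 1_b)$.

The Iwahori-fixed spaces of the $T_0(\chi\pi_1\times\mathbf 1_b)$ are the fibres of a finitely generated module on the torus of characters $\chi$. By upper semicontinuity, the fibre at $\chi=1$ has larger dimension than the Iwahori-fixed space of $\mathbf 1_t\times\pi$. The latter representation is the irreducible quotient of $T_0(\pi)$. So $T_0(\pi)$ is reducible. ∎

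## 7. Projective dimension

*Proof of Theorem D.* Now $t$ is any integer. Decomposing under a maximal compact subgroup of $G_m$ exhibits $\omega_{n,m}$ as a direct sum of finitely generated $G_n$-modules. Hecke algebras are finite over their noetherian centres, so projective dimension is detected on irreducible modules. We must therefore find the largest $r$ such that $T_r(\pi)\ne0$ for some irreducible $\pi$.

*Upper bound.* We show by induction on $n$, with $t$ fixed, that $T_r(\pi)\ne0$ implies $r(r+t+1)\le n$. This inequality is equivalent to $(r+1)(r+t)\le m$. We may assume that $r\ge1$, that $r+t\ge1$, and that $T_r$ vanishes on finite-length representations of all smaller groups. Then $\pi$ is supported on $\Gamma$.

Let $Z(\mathfrak n)$ be a constituent of $T_r(\pi)$. By Lemma 2.1(c), all its exponents begin with $1-s$ and end with $s-1$. Since $H_r(G_k,-)=0$ for $k<r$, formula (2.1) shows that the largest upper endpoint $b$ of $\mathfrak n$ satisfies $b\ge s+r-1$.

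A segment ending at $b$ precedes no other segment. By (Z2) it begins at $1-s$, so its length is at least $r+t$. Again by (Z2), every segment ending at $c>s-1$ is preceded by one ending at $c-1$, which is at least as long. So $\mathfrak n$ has at least $r+1$ segments of length at least $r+t$. Hence $m\ge(r+1)(r+t)$.

*Lower bound.* Let $d$ be the maximum in the theorem. Then $d\ge-t$, and we may assume $d\ge1$. By multiplying with characters outside $\nu^\Gamma$, we reduce to the case $n=d(d+t+1)$.

Take $\pi=U(d,s)$. Obtain $\mathfrak m_k$ from its multisegment by removing the upper endpoints of the $k$ lowest segments. By [KL], the terms of (2.1) are
$$\big(Z[1-s,s+k-1]\times Z(\mathfrak m_k)\big)\otimes H_*(G_k,\mathrm{St}_k),\qquad \max(0,-t)\le k\le d.$$
By (Z1), $\sigma=Z([1-s,s+d-1]+\mathfrak m_d)$ occurs once in the product for $k=d$. It does not occur for $k<d$, since a segment with the largest lower endpoint can only get shorter. Therefore, by [BW, Chapter X],
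$$[T_d(\pi):\sigma]=\dim H_d(G_d,\mathrm{St}_d)=1.\qquad\blacksquare$$
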